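\documentclass[11pt]{article}
\usepackage[letterpaper,margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mdframed}
\usepackage[hidelinks]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\MC}{\mathcal{C}}
\newcommand{\MB}{\mathcal{B}}
\newcommand{\MU}{\mathcal{U}}
\newcommand{\IMM}{\mathrm{IMM}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\jet}{jet}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Reconstruction of constant depth circuits in quasi-polynomial time\\ over characteristic zero fields}
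\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Worst case reconstruction of depth-3 arithmetic circuits has so far required small top fan-in or special multiplication gates. We remove these restrictions, and allow any constant depth. Given blackbox access to a polynomial computed by a constant depth circuit of size $s$ over a field of characteristic zero, our randomized algorithm finds a circuit computing exactly that polynomial in time $\exp((\log s)^{O(1)})$. There is no assumption on fan-in, rank, homogeneity or genericity. The output is a general arithmetic circuit.

The proof has two parts. First we show that algebraic natural proofs give worst case reconstruction algorithms, which is an arithmetic analogue of a theorem of Carmosino, Impagliazzo, Kabanets and Kolokolova. A natural proof is read as a partial differential equation for the unknown polynomial, and solving it produces a circuit. Then we construct natural proofs against constant depth circuits of exponential size, starting from a rank measure recently introduced by OpenAI for homogeneous depth five.

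The same tools give three more results for every constant depth. Iterated matrix multiplication needs size $\exp(n^{\Omega(1)})$ over every field. In characteristic zero there are explicit hitting sets of quasi-polynomial size, and every polynomial in the border of the class has a circuit of quasi-polynomial size.
\end{abstract}

\tableofcontents

\section{Introduction}\label{intro}

In the reconstruction problem we may evaluate an unknown polynomial $f\in\F[x_1,\ldots,x_n]$ of degree at most $d$ at points of our choice. We are promised that $f$ has a small circuit from some class, and we must find a small circuit for it. Interpolation solves the problem in time polynomial in $\binom{n+d}{d}$, which is exponential in general. Depth-2 circuits can be reconstructed in polynomial time. At depth $3$, progress has been measured by the fan-in of the top gate. Over characteristic zero, Sinha \cite{Sin16} treated top fan-in two, under a rank assumption, and a decade later Saraf, Shringi and Varadarajan \cite{SSV25} reached every constant top fan-in in quasi-polynomial time. To our knowledge no subexponential time algorithm was known for general depth-3 circuits, whatever form the output is allowed to take.

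We give a quasi-polynomial time algorithm for all constant depths. Let $\MC(n,s,\Delta)$ be the set of $n$-variate polynomials that have circuits of size at most $s$ and product-depth at most $\Delta$, and let $\overline{\MC}(n,s,\Delta)$ be its border (see Subsection \ref{model}). Depth-3 circuits $\Sigma\Pi\Sigma$ are the case $\Delta=1$. Throughout, $n,d,s\geq 2$, $\Delta\geq1$, and
\[
\eta=\eta(\Delta)=2\cdot 3^{2\Delta-1}.
\]

\begin{theorem}[Constant Depth Reconstruction Theorem]\label{main}
Let $\F$ have characteristic $0$, or be an infinite field of characteristic greater than $d$. There is a randomized algorithm which, given $n,d,s,\Delta$ and blackbox access to a polynomial $f\in\overline{\MC}(n,s,\Delta)$ of degree at most $d$, outputs with probability at least $0.99$ an arithmetic circuit computing $f$. It runs in time
\[
(nd)^{(C\log s)^{\eta}},
\]
where $C$ is an absolute constant. In particular, $\Sigma\Pi\Sigma$ circuits of arbitrary top fan-in can be reconstructed in time $(nd)^{O(\log^6 s)}$.
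\end{theorem}

One can always take $d\leq s^\Delta$, so for constant $\Delta$ and $n\le s$ the time is $\exp((\log s)^{O(1)})$. The algorithm is \emph{improper}: its output need not have constant depth. It therefore does not replace the algorithms of \cite{Sin16,SSV25} when one wants the multiplication gates themselves.

The algorithm comes from a general principle. For $z\in\F^n$ and $V\in\F^{n\times r}$, let
\[
f_{z,V}(w)=\text{the homogeneous part of degree $k$ of } f(z+Vw),\qquad w=(w_1,\ldots,w_r).
\]
This is an element of the space $H_{r,k}$ of forms of degree $k$ in $r$ variables. If $f$ is easy to compute then so is every $f_{z,V}$. An algebraic natural proof \cite{FSV18,GKSS17} is an efficiently computable nonzero polynomial that vanishes on the coefficient vectors of all easy forms.

\begin{theorem}[Natural Proofs Give Reconstruction]\label{natural}
Let $\F$ have characteristic $0$. Suppose we are given blackbox access to an $n$-variate polynomial $f$ of degree at most $d$, and a circuit of size at most $\sigma$ for a nonzero polynomial $P$ on $H_{r,k}$, of degree at most $\sigma$, with $P(f_{z,V})=0$ for all $z,V$. Then a randomized algorithm finds a circuit for $f$, with probability at least $0.99$, in time $\poly(\sigma,n^k,d^r)$.
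\end{theorem}

For quasi-polynomial time we need $r$ and $k$ to be polylogarithmic in $s$. That is, we need a natural proof against constant depth circuits of size $\exp(r^{\Omega(1)})$, while the known lower bounds for general constant depth are only quasi-polynomial. We construct such a proof. It also applies to $\IMM_{n,n}$, the $(1,1)$ entry of a product of $n$ matrices of size $n\times n$ whose entries are distinct variables.

\begin{theorem}[Exponential Lower Bound]\label{lower}
There is an absolute constant $c>0$ such that, over every field and for all $\Delta\ge1$, every circuit of product-depth $\Delta$ computing $\IMM_{n,n}$ has size at least $\exp(c\,n^{1/\eta})$.
\end{theorem}

\begin{corollary}\label{consequences}
Fix $\Delta$, let $\F$ have characteristic $0$, and let $n\leq s$.
\begin{enumerate}
\item Every polynomial in $\overline{\MC}(n,s,\Delta)$ has a circuit of size $\exp((\log s)^{O(1)})$.
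\item A hitting set for $\MC(n,s,\Delta)$ can be constructed in deterministic time $\exp((\log s)^{O(1)})$.
\end{enumerate}
\end{corollary}

\subsection{Previous Work and Connections}

Worst case reconstruction algorithms are known for the following classes, among others.
\begin{itemize}
\item Sparse polynomials \cite{KS01}.
\item $\Sigma\Pi\Sigma$ circuits of constant top fan-in over small finite fields \cite{Shp09,KS09}. Over characteristic zero, top fan-in two \cite{Sin16}, three \cite{SS25}, and any constant \cite{SSV25}.
\item Depth-3 powering and set-multilinear circuits of arbitrary top fan-in \cite{BBB00,KS06}. These algorithms are improper, like ours.
\item Sums of high powers of polynomials from a class that can itself be reconstructed \cite{KST26}.
\end{itemize}

For Boolean circuits, lower bounds led to quasi-polynomial time learning of $\mathsf{AC}^0$ \cite{LMN93}. Carmosino, Impagliazzo, Kabanets and Kolokolova \cite{CIKK16} then derived (improper) learning algorithms from arbitrary natural proofs. In the arithmetic setting, Kayal and Saha \cite{KS19} and Garg, Kayal and Saha \cite{GKS20} turned certain lower bounds into learning algorithms for \emph{non-degenerate} inputs. Theorem \ref{natural} works in the worst case.

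Two earlier uses of differential equations are close to ours. Guo, Kumar, Saptharishi and Solomon \cite{GKSS19} analyze a hitting set generator by rebuilding a polynomial, one degree at a time, from an algebraic relation among its Taylor components. Bhat, Dutta, Kaplan, Shpilka and Shringi (see the account in \cite{KST26}) use a linear differential operator along a line to deborder and reconstruct sums of few powers. In both, the order of the equation grows polynomially with a parameter of the circuit, its number of inputs or its top fan-in. By using an equation in $r$ variables we keep both $r$ and the order polylogarithmic.

Limaye, Srinivasan and Tavenas \cite{LST21} proved the first superpolynomial lower bounds for every constant depth, and Forbes \cite{For24} extended them to all fields. These arguments work at degree $O(\log n)$ and give quasi-polynomial bounds. Amireddy et al.\ \cite{AGKST23} recast the method in terms of shifted partial derivatives. Recently OpenAI \cite{Ope26} proved an $n^{\Omega(\sqrt n)}$ bound for homogeneous depth-5 circuits in characteristic zero. With the homogenization of \cite{SW01} this also gives an exponential bound at depth $3$. For these two models it is stronger than Theorem \ref{lower}.

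We take from \cite{Ope26} the idea of letting a bigraded polynomial act as an operator, and of bounding the rank of a product by reordering its commuting factors. Lemma \ref{product} is that argument in a different algebra. The irrational slope $\sqrt2$ is from \cite{LST21}, and writing a product as the exponential of a sum of logarithms underlies \cite{SW01}. Transferring a rank bound from characteristic zero to all fields also appears in \cite{For24}. Our additions are the argument with powers of ideals (Lemma \ref{power} and Theorem \ref{rankbound}), which handles inhomogeneous circuits of every depth, and a rank lower bound for $\IMM$ that holds in all characteristics.

The best hitting sets we know of for general constant depth had subexponential size \cite{LST21,AF22}. Dutta, Dwivedi and Saxena \cite{DDS21} showed that the border of $\Sigma\Pi\Sigma$ circuits of constant top fan-in has small branching programs.

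\subsection{Constant Depth Arithmetic Circuits}\label{model}

A circuit is a directed acyclic graph whose leaves are variables or field elements. Every other gate has at least one input, and computes either a linear combination or the product of its inputs. Fan-in and fan-out are unbounded. The \emph{size} is the number of vertices plus the number of wires. The \emph{level} of a gate is the largest number of product gates on a path ending at that gate, counting the gate itself. The \emph{product-depth} is the level of the output.

\begin{definition}[Border]
$\overline{\MC}(n,s,\Delta)$ consists of the $f\in\F[x_1,\ldots,x_n]$ that lie in the Zariski closure of $\MC(n,s,\Delta)$. The closure is taken over $\overline{\F}$, in the space of polynomials of degree at most $s^\Delta$.
\end{definition}

Field operations and blackbox queries have unit cost, and we can sample from a subset of $\F$ of any prescribed size. Bit complexity and finite fields are discussed in Subsection \ref{final}.

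\subsection{Notation}

We use three tuples of variables: $x=(x_1,\ldots,x_n)$, $y=(y_1,\ldots,y_r)$ and $w=(w_1,\ldots,w_r)$. The ideal generated by $x_1,\ldots,x_n$ is written $(x)$, and $\F[y]_{\leq d}$ is the space of polynomials of degree at most $d$. For a polynomial map $Q$, the differential $\dd Q_g(h)$ is the coefficient of $\tau$ in $Q(g+\tau h)$. For a polynomial $G(y)$ put
\[
\jet G=\text{the part of $G(y+w)$ of degree $k$ in $w$}.
\]
This is a form in $w$ whose coefficients are polynomials in $y$. Directly from the definitions,
\begin{equation}\label{jeteq}
G(y)=f(z+Vy)\quad\Longrightarrow\quad \jet G=f_{z+Vy,\,V}.
\end{equation}

In characteristic $0$ or greater than $j$, an $n$-variate polynomial of degree at most $j$ can be interpolated from its values on $\{\alpha\in\N^n:\sum_i\alpha_i\leq j\}$. This set has at most $(n+1)^j$ points.

\subsection{Summary of Technical Ideas}

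\paragraph{From an equation to a circuit.}
By \eqref{jeteq}, a polynomial $Q$ that vanishes on all $f_{z,V}$ gives a differential equation $Q(\jet G)=0$ for every $r$-dimensional restriction $G$ of $f$. Fix a random affine subspace of dimension $r-1$, and learn all derivatives of $f$ of order less than $k$ along it. Now add one more direction $x$ to the subspace. As in the Cauchy--Kovalevskaya theorem, the equation and the learned data determine the restriction of $f$ to the larger subspace. This restriction has only $d^{O(r)}$ coefficients, and the procedure that finds them is the same for every $x$. That procedure is the circuit we output.

\paragraph{From a shallow circuit to an equation.}
Near a point where no gate vanishes, a circuit of product-depth $\Delta$ is a network of linear combinations and $2\Delta$ layers of univariate power series, namely $\log$ and $\exp$. A power series in a polynomial $u$ of degree $t$ has degree at most $mt$ modulo $u^m$. So the high degree parts of $f$ lie in a sum of at most $s$ ideals, each a high power of an ideal with few generators of low degree. We show that multiplication by an element of such a power has small rank on a suitable space. A minor of the multiplication matrix is the equation we need.

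\section{An Illustrative Example}

Let $f=\ell(x)^d$ for an unknown linear form $\ell$. Choose points $z,v$ with $\ell(z)\ell(v)\neq0$, and consider
\[
G(x;y_1,y_2)=f(z+y_1v+y_2x).
\]
Its Hessian in $y$ has rank at most one. Using subscripts for derivatives in $y$, this says $G_{11}G_{22}=G_{12}^2$. The value of $G_{11}$ at $y=0$ is a nonzero scalar \emph{that does not depend on $x$}. Hence
\[
G_{22}=G_{12}^2/G_{11}
\]
holds for power series in $y$ with coefficients in $\F[x]$. The identity gives the coefficients of $y_2^2,y_2^3,\ldots$ in terms of the coefficients of $1$ and $y_2$. Those two are $f(z+y_1v)$ and $\sum_i x_i(\partial_if)(z+y_1v)$, which are easy to interpolate. So $\poly(n,d)$ additions and multiplications produce all coefficients of $G$ from $x_1,\ldots,x_n$. This gives a circuit for $G(x;0,1)=f(z+x)$.

We never looked for $\ell$. For a sum of $s$ powers we can replace the Hessian by the matrix of partial derivatives of order $k/2$ of $f_{z,V}$. Its rank is at most $s$, which is a nontrivial condition for some $r,k=O(\log s)$. The next section shows that any equation will do.

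\section{Reconstruction from a Regular Equation}\label{solve}

\begin{definition}[Regular Equation]
A polynomial $Q$ on $H_{r,k}$ is a \emph{regular equation for $f$ at $(z,V)$} if
\begin{enumerate}
\item $Q(f_{z',V'})$ is the zero polynomial in the entries of $z'$ and $V'$, and
\item the linear functional $\dd Q_{g}$ is nonzero for $g=f_{z,V}$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{regular}
Let $1\leq k\leq d$, and let $\F$ have characteristic $0$ or greater than $d$. Suppose we have blackbox access to $f$ of degree at most $d$, a pair $(z,V)$, and a circuit of size $\sigma$ for a regular equation $Q$ for $f$ at $(z,V)$. Then we can construct a circuit for $f$ in deterministic time $\poly(\sigma,n^k,d^r)$.
\end{theorem}

\subsection{Known and Unknown Parts}

Put $g=f_{z,V}$. For a linear form $c(w)=\sum_i c_iw_i$ we have
\[
\dd Q_g(c(w)^k)=\sum_{|\alpha|=k}\frac{k!}{\alpha_1!\cdots\alpha_r!}\,\dd Q_g(w^\alpha)\,c_1^{\alpha_1}\cdots c_r^{\alpha_r}.
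\]
Since $k!\neq0$ in $\F$, this is a nonzero form of degree $k$ in the $c_i$. So we can fix $(c_1,\ldots,c_r)\in\{0,\ldots,k\}^r$ with
\begin{equation}\label{nonchar}
\dd Q_g(c(w)^k)\neq0 .
\end{equation}
Define
\[
G(x;y)=f\bigl(z+Vy+c(y)\,x\bigr)=\sum_{j=0}^dG_j(x;y),
\]
where $G_j$ is homogeneous of degree $j$ in $x$. Each $G_j$ has degree at most $d$ in $y$ and is divisible by $c(y)^j$. Also $G_0=f(z+Vy)$. The \emph{known} and \emph{unknown} parts of $G$ are
\[
K=\sum_{j<k}G_j,\qquad U=\sum_{j\geq k}G_j .
\]
Let $\MU$ be the space of multiples of $c(y)^k$ in $\F[y]_{\leq d}$. Then $U\in\MU\otimes\F[x]$, and $U\equiv0 \bmod (x)$.

Let $\mathcal R=\F[y]/(y)^{d+1}$, and define a polynomial map between finite dimensional spaces by
\[
\Phi:\F[y]_{\leq d}\to \mathcal R,\qquad \Phi(B)=Q(\jet B)\bmod (y)^{d+1}.
\]
We may apply $\Phi$ to vectors with coordinates in $\F[x]$. Write $G=f(z+V_xy)$, where $V_xy=Vy+c(y)x$. By \eqref{jeteq} and the first property of a regular equation,
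\begin{equation}\label{pde}
\Phi(K+U)=0\qquad\text{identically in }x.
\end{equation}
Let $L:\MU\to \mathcal R$ be the restriction of $\dd\Phi_{G_0}$ to $\MU$. It is a matrix over $\F$ and does not involve $x$.

\begin{claim}\label{injective}
$L$ is injective.
\end{claim}

\begin{proof}
After the same linear change of coordinates in $y$ and $w$ we may assume that $c(y)=y_r$. Write $y'=(y_1,\ldots,y_{r-1})$. A nonzero $B\in\MU$ satisfies $B\equiv y_r^jB_j(y')\bmod y_r^{j+1}$ for some $k\leq j\leq d$ and some nonzero $B_j$ of degree at most $d-j$. Expanding $B(y+w)$ gives
\[
\jet B\equiv\binom{j}{k}\,y_r^{j-k}B_j(y')\,w_r^k \pmod{y_r^{j-k+1}}.
\]
Now $L(B)$ is the class in $\mathcal R$ of the polynomial $\dd Q_{\jet G_0}(\jet B)$. The terms of this polynomial that have degree $j-k$ in $y_r$ add up to
\[
\binom{j}{k}\,y_r^{j-k}B_j(y')\,\theta(y',0),\qquad\text{where }\ \theta(y)=\dd Q_{\jet G_0}(w_r^k).
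\]
At $y=0$ we have $\jet G_0=g$, so $\theta(0)\neq0$ by \eqref{nonchar}. Also $\binom jk\neq0$ in $\F$, since $j\leq d$. So the displayed polynomial has a nonzero term of degree at most $(j-k)+(d-j)\leq d$. This term survives in $\mathcal R$.
\end{proof}

\subsection{Solving the Equation}

\begin{mdframed}
\textbf{Algorithm 1: \textsc{Solve}}$(f,Q,z,V)$
\begin{enumerate}
\item Interpolate $f(z+Vw)$ to get $g$. Search $\{0,\ldots,k\}^r$ for a form $c$ satisfying \eqref{nonchar}.
\item Interpolate $K(x;y)$.
\item Compute $L$ and a linear map $\Lambda:\mathcal R\to\MU$ such that $\Lambda L$ is the identity.
\item Build a circuit with inputs $x$ for the coordinates of $U^{(d)}$, where
\[
U^{(0)}=0,\qquad U^{(i+1)}=U^{(i)}-\Lambda\,\Phi(K+U^{(i)}).
\]
\item Split each gate into its homogeneous parts of degrees $0,\ldots,d$ in $x$. This gives a circuit for the truncation $\widetilde U$ of $U^{(d)}$ to degree $d$ in $x$.
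\item Choose $y^*\in\F^r$ with $c(y^*)=1$. Return a circuit for $(K+\widetilde U)(x-z-Vy^*;\,y^*)$.
\end{enumerate}
\end{mdframed}

\paragraph{Correctness.}
Put $E_i=U^{(i)}-U\in\MU\otimes\F[x]$. We claim that $E_i\equiv0\bmod(x)^{i+1}$. This holds for $i=0$. Suppose it holds for $i$, and expand $\Phi$ around $G=K+U$. The constant term vanishes by \eqref{pde}. Terms of order two or more in $E_i$ lie in $(x)^{2i+2}\subseteq(x)^{i+2}$. Since $G\equiv G_0\bmod(x)$, we get
\[
\Phi(G+E_i)\equiv \dd\Phi_G(E_i)\equiv L(E_i)\pmod{(x)^{i+2}}.
\]
Hence $E_{i+1}=E_i-\Lambda\Phi(G+E_i)\equiv0\bmod(x)^{i+2}$, as claimed. As $U$ has degree at most $d$ in $x$, it follows that $\widetilde U=U$. The output computes $G(x-z-Vy^*;y^*)=f(x)$.

\paragraph{Time Complexity.}
The spaces $H_{r,k}$, $\MU$ and $\mathcal R$ have dimension at most $(d+1)^r$. One value of $K$ is obtained from $d+1$ queries, by interpolating $\tau\mapsto G(\tau x;y)$. Since $K$ has degree less than $k$ in $x$ and at most $d$ in $y$, Step 2 needs at most $(n+1)^k(d+1)^r$ values.

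The map $\jet$ is linear. So running the circuit for $Q$ over the algebra $\mathcal R$ gives a circuit of size $\poly(\sigma,d^r)$ for $\Phi$. Differentiating it gate by gate at $G_0$ gives $L$, and Gaussian elimination gives $\Lambda$. Step 4 wires together $d$ copies of $\Lambda\Phi$ and a sum of monomials for each coordinate of $K$. It does not expand any polynomial in $x$. Step 5 costs a factor of $O(d^2)$, after reducing fan-in to two. This proves Theorem \ref{regular}. \qed

\subsection{Reconstruction from Any Natural Proof}

\begin{proof}[Proof of Theorem \ref{natural}]
If $d<k$ we interpolate $f$, so assume $k\leq d$. For $h\in H_{r,k}$ write
\[
P(f_{z,V}+\tau h)=\sum_{i\ge0}P_i(z,V,h)\,\tau^i.
\]
Each $P_i$ has degree at most $\sigma d$. We have $P_0=0$, and some $P_i$ is nonzero because $P\neq0$. Let $j+1$ be the least such index. Choose the entries of $z,V,h$ at random from a set of size $100\sigma d$. By the Schwartz--Zippel lemma, $P_{j+1}(z,V,h)\neq0$ with probability at least $0.99$. In that case we can read $j$ off the univariate polynomial above.

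For this $h$, let $Q(g)$ be the coefficient of $\tau^j$ in $P(g+\tau h)$. Interpolation in $\tau$ gives a circuit of size $\poly(\sigma,d^r)$ for $Q$. We have $Q(f_{z',V'})=P_j(z',V',h)=0$ identically, while
\[
\dd Q_{f_{z,V}}(h)=(j+1)P_{j+1}(z,V,h)\neq0.
\]
So $Q$ is a regular equation at $(z,V)$, and Theorem \ref{regular} applies.
\end{proof}

\paragraph{Remark.}
The theorem also applies to unrestricted circuits. If $f$ has size $s$, then $f_{z,V}$ has size $O(k^2(s+nr))$. Suppose that for each large $r$ some nonzero polynomial on $H_{r,r}$, of size and degree $2^{O(r)}$, vanishes on all forms of circuit size at most $S(r)$, where $S(r)=r^{\omega(1)}$. For $n,d\leq s$ we can then take $r=k=s^{o(1)}$. Given these polynomials as advice, general circuits of size $s$ can be reconstructed in time $\exp(s^{o(1)})$.

\section{Reconstruction for Constant Depth}\label{equations}

\subsection{A Multiplication Matrix}

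\begin{definition}\label{parameters}
For an integer $p\geq1$ we fix
\[
q=\lfloor\sqrt2\,p\rfloor,\quad k=p+q,\quad v=24k^2,\quad r=2v,\quad
a=\Bigl\lfloor\frac{v}{1+e^{\sqrt2}}\Bigr\rfloor,\quad b=\Bigl\lfloor\frac{v}{1+e^{-1}}\Bigr\rfloor .
\]
For $\omega=(i,j)\in\N^2$ put $|\omega|=i+j$ and $\varphi(\omega)=\sqrt2\,i-j$. Thus $0\leq\varphi(p,q)<1$.
\end{definition}

The \emph{bidegree} of a monomial in $w$ is the pair formed by its degree in $w_1,\ldots,w_v$ and its degree in $w_{v+1},\ldots,w_r$. We write $g_\omega$ for the part of $g$ of bidegree $\omega$. Consider the algebra
\[
A=\F[w]/(w_1^2,\ldots,w_r^2).
\]
For $\omega=(i,j)$ with $|\omega|\leq k$, let $A(\omega)\subseteq A$ be spanned by the multilinear monomials of bidegree $(a+i,b+j)$. Its dimension is
\[
D(\omega)=\binom{v}{a+i}\binom{v}{b+j}.
\]
Put $D=D(0,0)$. For $g\in H_{r,k}$ define
\[
M(g):A(0,0)\to A(p,q),\qquad h\mapsto g_{(p,q)}\,h.
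\]
In the monomial bases, $M(g)$ has at most $2^r$ rows and columns, and each entry is zero or a coefficient of $g$. In particular $M$ is linear in $g$.

\begin{lemma}\label{dimension}
If $|\omega|\leq k$ then $e^{\varphi(\omega)-1}D\leq D(\omega)\leq e^{\varphi(\omega)+1}D$.
\end{lemma}

\begin{proof}
See Appendix \ref{estimates}.
\end{proof}

\begin{lemma}[Expansion]\label{expansion}
Let $|\omega+\omega'|\leq k$ and let $X\subseteq A(\omega)$ be a subspace. Let $Y\subseteq A(\omega+\omega')$ be the sum of the spaces $\mu X$, over all monomials $\mu$ of bidegree $\omega'$. Then
\[
\frac{\dim Y}{D(\omega+\omega')}\geq\frac{\dim X}{D(\omega)}.
\]
\end{lemma}

\begin{proof}
Order monomials lexicographically. The dimension of a subspace equals the number of distinct leading monomials of its nonzero elements. Suppose $h\in X$ has leading monomial $\nu$ and $\mu\nu$ is multilinear. Then $\mu\nu$ is the leading monomial of $\mu h$ in $A$. So the leading monomials of $Y$ include all neighbors of the leading monomials of $X$, in the divisibility graph between the monomial bases of $A(\omega)$ and $A(\omega+\omega')$. This bipartite graph is biregular with positive degrees. Counting edges gives the inequality.
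\end{proof}

\subsection{Products and Powers of Ideals}

\begin{lemma}[after \cite{Ope26}]\label{product}
Let $g$ be a product of bihomogeneous polynomials whose bidegrees $\omega_1,\omega_2,\ldots$ add up to $(p,q)$. Then
\[
\rank M(g)\leq e^{3/2}D\exp\Bigl(-\frac12\sum_i|\varphi(\omega_i)|\Bigr).
\]
\end{lemma}

\begin{proof}
Let $\omega^-$ be the sum of those $\omega_i$ with $\varphi(\omega_i)<0$. Multiplying by the corresponding factors first shows that $M(g)$ factors through $A(\omega^-)$. Moreover $2\varphi(\omega^-)=\varphi(p,q)-\sum_i|\varphi(\omega_i)|$. Now use $\varphi(p,q)<1$ and Lemma \ref{dimension}.
\end{proof}

Fix an integer $\lambda\geq1$. For an integer $t\geq1$ put
\[
m(t)=12t(40t+\lambda),\qquad \Omega_t=\{\omega\in\N^2:1\leq|\omega|\leq t\}.
\]

\begin{claim}\label{calculation}
With $\beta$ ranging over the vectors in $\N^{\Omega_t}$ whose entries add up to $m(t)$,
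\[
\sum_\beta\exp\Bigl(-\frac12\sum_{\omega\in\Omega_t}\beta_\omega|\varphi(\omega)|\Bigr)\leq e^{-\lambda}.
\]
\end{claim}

\begin{proof}
See Appendix \ref{estimates}.
\end{proof}

For a polynomial $u(w)$, let $J(u,t)$ be the $m(t)$-th power of the ideal generated by $\{u_\omega:\omega\in\Omega_t\}$. It is essential that there is only one generator in each bidegree. Products of generators are then indexed by multisets of bidegrees, which are far fewer than sequences of bidegrees.

\begin{lemma}\label{power}
If $g\in J(u,t)$ has bidegree $(p,q)$, then $\rank M(g)\leq5e^{-\lambda}D$.
\end{lemma}

\begin{proof}
Write $g=\sum_\beta h_\beta\prod_{\omega}u_\omega^{\beta_\omega}$, with $\beta$ as in Claim \ref{calculation}. Taking the part of bidegree $(p,q)$, we may assume that each $h_\beta$ is bihomogeneous and that each nonzero summand has bidegree $(p,q)$. Apply Lemma \ref{product} to each summand, and drop the contribution of $h_\beta$ from the exponent. Subadditivity of rank and Claim \ref{calculation} give the bound $e^{3/2}e^{-\lambda}D$.
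\end{proof}

\subsection{The Rank Bound}

\begin{theorem}\label{rankbound}
Let $\F$ be any field, let $\lambda\geq1$ be an integer, and suppose that $k\geq(12000\lambda)^{\eta/2}$. Then for every $f\in\overline{\MC}(n,s,\Delta)$ and all $z,V$ over $\overline\F$,
\[
\rank M(f_{z,V})\leq 5s\,e^{-\lambda}D.
\]
\end{theorem}

\begin{proof}
We proceed in four steps.

\medskip\noindent\emph{Step 1: Reduction to positive real numbers.}
The conclusion says that all minors of order greater than $5se^{-\lambda}D$ vanish. These minors are polynomials in the coefficients of $f$, so it suffices to treat $f\in\MC(n,s,\Delta)$ over $\overline\F$. Fix the graph of a circuit for $f$, keeping only gates that lead to the output. Treat its constant leaves, the coefficients at its sum gates, and the entries of $z$ and $V$ as indeterminates. Each minor becomes a polynomial with integer coefficients. If it vanishes at all positive real points, it is the zero polynomial, and so it vanishes over every field. We may therefore assume that $\F=\R$ and that all these numbers are positive. Then every gate has a positive value at $z$.

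\medskip\noindent\emph{Step 2: The ideal.}
Define $t_0=1$ and $t_{i+1}=t_i\,m(t_i)$. Then $\lambda\leq t_1\leq492\lambda$. For $i\geq1$ we have $t_{i+1}\leq492\,t_i^3$, and so $23t_{i+1}\leq(23t_i)^3$. Hence
\begin{equation}\label{threshold}
t_{2\Delta}<(12000\lambda)^{3^{2\Delta-1}}\leq k.
\end{equation}

We work in $\R[w]/(w)^{k+1}$. After the substitution $x=z+Vw$, each gate $\gamma$ computes a positive scalar times $1+h_\gamma$, where $h_\gamma$ has no constant term. At a leaf, $h_\gamma$ is a linear form. At a sum gate, $h_\gamma$ is a linear combination of the elements $h_{\gamma'}$ of its inputs. At a product gate,
\[
h_\gamma=\exp(u_\gamma)-1,\qquad u_\gamma=\sum_{\gamma'\to\gamma}\log(1+h_{\gamma'}),
\]
where the sum is over the wires entering $\gamma$. For each product gate $\gamma$, of level $\ell$ say, take the ideals
\[
J(u_\gamma,t_{2\ell-1})\qquad\text{and}\qquad J(h_{\gamma'},t_{2\ell-2})\ \text{ for each wire }\gamma'\to\gamma.
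\]
There are at most $s$ ideals in all. Each is generated by bihomogeneous elements. Let $I$ be their sum.

\medskip\noindent\emph{Step 3: Every gate has low degree modulo $I$.}
Call an element with no constant term \emph{$t$-bounded} if all its homogeneous parts of degree greater than $t$ lie in $I$. Since $I$ is homogeneous, this is the same as being congruent modulo $I$ to a polynomial of degree at most $t$. The $t$-bounded elements form a vector space. We also have the following rule.
\begin{quote}
Suppose that $u$ is $t$-bounded, $J(u,t)\subseteq I$, and $\psi$ is a univariate power series with $\psi(0)=0$. Then $\psi(u)$ is $t\,m(t)$-bounded.
\end{quote}
Indeed, let $\bar u=\sum_{\omega\in\Omega_t}u_\omega$. Then $u\equiv\bar u\bmod I$ and $\bar u^{m(t)}\in J(u,t)$. Hence $\psi(u)$ is congruent to a linear combination of the powers $\bar u^j$ with $j<m(t)$, which proves the rule.

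We claim that $h_\gamma$ is $t_{2\ell}$-bounded for every gate $\gamma$ of level $\ell$. This holds at the leaves and is preserved at sum gates. At a product gate of level $\ell$, each input $h_{\gamma'}$ is $t_{2\ell-2}$-bounded by induction. By the rule, each $\log(1+h_{\gamma'})$ is $t_{2\ell-1}$-bounded, and so is their sum $u_\gamma$. By the rule again, $h_\gamma$ is $t_{2\ell}$-bounded.

\medskip\noindent\emph{Step 4: The output gate.}
By Step 3 and \eqref{threshold}, the degree $k$ form $f_{z,V}$ lies in $I$. Its part of bidegree $(p,q)$ is therefore a sum of at most $s$ forms of bidegree $(p,q)$, each in one of the ideals of Step 2. This is a statement in degree $k$, so it also holds in $\R[w]$. Lemma \ref{power} and subadditivity of rank finish the proof.
\end{proof}

\subsection{The Complete Algorithm}\label{final}

A \emph{bordering minor} of a square submatrix is the determinant obtained by adding one row and one column to it.

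\begin{mdframed}
\textbf{Algorithm 2: \textsc{Reconstruct}}$(f,n,d,s,\Delta)$
\begin{enumerate}
\item Put $\lambda=\lceil\ln(20s)\rceil$ and $p=(12000\lambda)^{\eta/2}$. Fix the parameters of Definition \ref{parameters}. If $d<k$, interpolate $f$ and return it as a sum of monomials.
\item Choose the entries of $z\in\F^n$ and $V\in\F^{n\times r}$ at random from a set of size $100dD$. Compute $g=f_{z,V}$ by interpolation.
\item Compute $\rho=\rank M(g)$ and the position of an invertible $\rho\times\rho$ submatrix.
\item Regard the bordering minors of that submatrix as polynomials on $H_{r,k}$. Find such a minor $Q$, and a multilinear monomial $\mu$ of bidegree $(p,q)$, with $\dd Q_g(\mu)\neq0$.
\item Return \textsc{Solve}$(f,Q,z,V)$.
\end{enumerate}
\end{mdframed}

\paragraph{Correctness.}
Let $T=M(g)$. Theorem \ref{rankbound} gives $\rho\leq D/4$, so $\dim\ker T\geq3D/4$. By Lemmas \ref{expansion} and \ref{dimension}, the spaces $M(\mu)\ker T$ together span a space of dimension at least
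\[
\frac34\,D(p,q)\geq\frac{3D}{4e}>\frac D4\geq\dim\im T.
\]
So $M(\mu)\ker T\not\subseteq\im T$ for some $\mu$. By Lemma \ref{tangent}, the search in Step 4 succeeds.

Let $\rho^*$ be the rank of $M(f_{z',V'})$ when the entries of $z',V'$ are indeterminates. The entries of this matrix have degree at most $d$, so it has a nonzero minor of order $\rho^*$ and degree at most $dD$. By the Schwartz--Zippel lemma, $\rho=\rho^*$ with probability at least $0.99$. In that case $Q$ is a minor of order $\rho^*+1$, and $Q(f_{z',V'})$ vanishes identically. Thus $Q$ is a regular equation for $f$ at $(z,V)$. By Theorem \ref{regular}, the output computes $f$.

\paragraph{Time Complexity.}
Step 1 takes time $\poly(n^k)$, and Steps 2--4 take time $\poly(n,d^r)$. The division-free determinant algorithm of \cite{Ber84} gives a circuit of size $2^{O(r)}$ for $Q$. So Step 5 takes time $\poly(n^k,d^r)$. Finally $k\leq r=48k^2\leq432(12000\lambda)^{\eta}$. This proves Theorem \ref{main}. The output is no larger than the running time, so part 1 of Corollary \ref{consequences} follows too. \qed

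\paragraph{Remark.}
Over $\Q$ all queries can be integer points with $O(r+\log d)$ bits per coordinate. The algorithm only solves linear systems and computes determinants and their derivatives, over $\Q$ or over $\mathcal R$. The iteration in Algorithm 1 is wired into the output and is never evaluated. So the bit complexity is polynomial in the stated bound and in the length of the blackbox answers. The proof also works for a finite field of characteristic greater than $d$ with at least $100dD$ elements. For smaller fields of such characteristic, one works and queries in an extension of degree $O(r)$.

\section{Lower Bounds and Identity Testing}\label{applications}

\subsection{Iterated Matrix Multiplication}

We keep the parameters of Definition \ref{parameters}. The plan is to write down a product of matrices of linear forms in which every factor acts on $A$ as an almost invertible map.

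\begin{lemma}\label{highrank}
Let $\F$ be infinite and let $W=(400k)^2$. There are $k$ matrices of linear forms in $w$, each with at most $4W$ rows and columns, such that some entry $g$ of their product satisfies $\rank M(g)\geq D/(8W)$.
\end{lemma}

\begin{proof}
Take the following lattice path $\omega_0=(0,0),\omega_1,\ldots,\omega_k=(p,q)$. For $j=1,\ldots,p$, increase the first coordinate to $j$, and then increase the second in unit steps to $\lfloor\sqrt2\,j\rfloor$. Along this path $0\leq\varphi(\omega_i)<3$. By Lemma \ref{dimension}, $D_i=D(\omega_i)$ lies between $D/e$ and $e^4D$. Put $W_i=\lceil WD/D_i\rceil$. Then
\[
W_0=W,\qquad W_i\leq4W,\qquad WD\leq W_iD_i\leq WD+e^4D.
\]

Let $\MB_i$ be the space of maps $A(\omega_{i-1})\to A(\omega_i)$ given by multiplication by linear forms of bidegree $\omega_i-\omega_{i-1}$. By Lemma \ref{expansion} it satisfies the hypothesis of Lemma \ref{blowup}. So there is a $W_i\times W_{i-1}$ matrix $X_i$ of such forms for which the map
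\[
X_i:A(\omega_{i-1})^{W_{i-1}}\to A(\omega_i)^{W_i}
\]
has a kernel of dimension at most $\sqrt{e^8D^2+8We^8D^2}\leq3e^4\sqrt W\,D$. The kernel of $X_k\cdots X_1$ then has dimension at most $3e^4k\sqrt W\,D\leq WD/2$. So this composition has rank at least $WD/2$. It is a block matrix with at most $4W^2$ blocks $M(g)$, one for each entry $g$ of the matrix product. One of the blocks has rank at least $D/(8W)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
We may extend the field, so assume that it is infinite. Let $f=\IMM_{n,n}$ have a circuit of size $s$ and product-depth $\Delta$. Since $f$ depends on at least $n$ variables, $s\geq n\geq2$. By decreasing $c$ we may assume that $n$ exceeds any given absolute constant. Choose $p$ as large as possible subject to $4W\leq n$, so that $k=\Theta(\sqrt n)$.

Let $g$ be given by Lemma \ref{highrank}. Permute rows and columns so that it is the $(1,1)$ entry, pad the matrices with zeros, and append identity matrices. This expresses $g$ as $f(z+Vw)$ for some $z,V$. As $g$ is homogeneous of degree $k$, we have $g=f_{z,V}$.

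Let $\lambda=\lfloor k^{2/\eta}/12000\rfloor$. If $\lambda\geq1$, Theorem \ref{rankbound} gives $D/(8W)\leq5se^{-\lambda}D$, and so
\[
e^\lambda\leq40Ws\leq10s^2.
\]
This inequality also holds when $\lambda=0$. Since $s\geq2$, we get $\ln s=\Omega(\lambda+1)=\Omega(n^{1/\eta})$, with absolute constants.
\end{proof}

The polynomial $\IMM_{n,n}$ is a projection of a determinant, and of a permanent, of order $\poly(n)$ \cite{Val79}. So these also need size $\exp(n^{\Omega(1)})$ at every constant depth.

\subsection{Hitting Sets}

A hitting set for a class contains a nonzero point of every nonzero polynomial in the class. We insert Theorem \ref{lower} into the generator of Kabanets and Impagliazzo \cite{KI04}, and use the following closure theorem.

\begin{theorem}[\cite{BKRRSS25}]\label{factors}
Over an algebraically closed field of characteristic $0$, suppose that an $n$-variate nonzero polynomial of degree $d$ has a circuit of size $s$ and depth $\delta$. Then each of its factors has a circuit of size $\poly(s,n,d)$ and depth $\delta+O(1)$.
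\end{theorem}

Merging consecutive sum gates turns product-depth $\Delta$ into depth at most $2\Delta+1$, at polynomial cost.

\begin{proof}[Proof of Corollary \ref{consequences}, part 2]
Let $P=\IMM_{N,N}$, where $N\geq\log_2 s$ is chosen below. It is multilinear in $N^3$ variables. Take a Nisan--Wigderson design \cite{NW94}: explicit sets $S_1,\ldots,S_n$ of size $N^3$, in a universe of size $O(N^6)$, with pairwise intersections of size at most $\log_2n$. Let $\xi$ be a tuple of variables indexed by the universe. We claim that for every nonzero $f\in\MC(n,s,\Delta)$,
\begin{equation}\label{generator}
f\bigl(P(\xi_{S_1}),\ldots,P(\xi_{S_n})\bigr)\neq0.
\end{equation}

Suppose not. Make the substitutions one at a time, and let the $i$-th be the first that gives zero. In the polynomial just before that step, fix all variables except $x_i$ and $\xi_{S_i}$ so that it stays nonzero. The result is divisible by $x_i-P(\xi_{S_i})$. Each $P(\xi_{S_j})$ with $j<i$ has become a sum of at most $n$ multilinear monomials. So the result has product-depth at most $\Delta+1$, and size and degree $s^{O(1)}$. By Theorem \ref{factors}, $P$ has a circuit over $\overline\F$ of size $(sN)^{C'}$ and product-depth $\Delta'$, where $C'$ and $\Delta'$ depend only on $\Delta$. This contradicts Theorem \ref{lower} for a suitable $N=(\log s)^{O(1)}$.

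The polynomial in \eqref{generator} has $O(N^6)$ variables and degree at most $Ns^\Delta$. So it is nonzero at some point $\xi$ with coordinates in $\{0,\ldots,Ns^\Delta\}$. The images of these points under $\xi\mapsto(P(\xi_{S_i}))_{i\le n}$ form the hitting set.
\end{proof}

\section{Conclusion and Future Work}

We showed that constant depth circuits over characteristic zero can be reconstructed, in the worst case, in randomized quasi-polynomial time. The algorithm never locates a gate. It solves a differential equation supplied by a lower bound. Three questions remain open.
\begin{itemize}
\item \textbf{Proper reconstruction.} Can the output have constant depth and quasi-polynomial size? An algorithm that does this on the whole border, where ours works, would show that approximation adds little to the power of constant depth circuits.
\item \textbf{Derandomization.} Algorithm 2 uses randomness only to find a pair $(z,V)$ that maximizes the rank of $M(f_{z,V})$. Our hitting sets do not apply to the large determinants involved.
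\item \textbf{Small characteristic.} Theorem \ref{rankbound} holds over every field. Theorem \ref{regular} needs the binomial coefficients $\binom jk$, for $k\leq j\leq d$, to be nonzero.
\end{itemize}

\appendix

\section{Tools from Linear Algebra}

The first lemma is a standard computation that goes back to Flanders \cite{Fla62}.

\begin{lemma}\label{tangent}
Let $T$ and $N$ be matrices of the same shape with $N\ker T\not\subseteq\im T$. Fix an invertible submatrix of $T$ of order $\rank T$. Then some bordering minor of that submatrix, evaluated at $T+\tau N$, has a nonzero coefficient of $\tau$.

Consequently, if $T$ has maximum rank in a linear space of matrices over an infinite field, then $N\ker T\subseteq\im T$ for all $N$ in that space.
\end{lemma}

\begin{proof}
If $T=0$, the bordering minors are the entries and the claim is clear. Otherwise write $T$ in blocks $T_{ij}$, with $T_{11}$ the chosen submatrix. Then $T_{22}=T_{21}T_{11}^{-1}T_{12}$. Put
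\[
X=\begin{pmatrix}-T_{21}T_{11}^{-1}&\mathrm{Id}\end{pmatrix},\qquad
Y=\begin{pmatrix}-T_{11}^{-1}T_{12}\\ \mathrm{Id}\end{pmatrix}.
\]
We have $\ker X=\im T$ and $\im Y=\ker T$, so $XNY\neq0$. The Schur complement of the top left block of $T+\tau N$ is $\tau XNY+O(\tau^2)$. Up to sign, the bordering minors are its entries multiplied by $\det T_{11}+O(\tau)$. This proves the first statement. Over an infinite field it gives a value of $\tau$ with $\rank(T+\tau N)>\rank T$, which proves the second.
\end{proof}

Block matrices with entries in a given matrix space are a standard tool in the study of non-commutative rank (see for example \cite{DM17}). We need the following estimate for rectangular ones.

\begin{lemma}\label{blowup}
Let $\F$ be infinite, let $E,E'\geq1$, and let $\MB$ be a linear space of maps $\F^{E}\to\F^{E'}$. Suppose that $\dim\sum_{B\in\MB}BX\geq(E'/E)\dim X$ for every subspace $X\subseteq\F^E$. Let $\kappa(i,j)$ be the least dimension of the kernel of a block matrix with $i$ block columns, $j$ block rows, and all blocks in $\MB$. Then
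\[
\kappa(i,j)^2\leq(iE-jE')^2+(i+j)EE'.
\]
\end{lemma}

\begin{proof}
We use induction on $i+j$. The bound holds when $ij=0$, since $\kappa(0,j)=0$ and $\kappa(i,0)=iE$. Let $i,j\geq1$. Choose a block matrix $T$ such that $T$, the matrix without its last block row, and the matrix without its last block column all have the maximum possible rank. These are three nonempty Zariski open conditions, so such a $T$ exists.

Let $X$ be the projection of $\ker T$ to the last block of coordinates. Let $Y$ consist of the vectors $u\in\F^{E'}$ with $(0,\ldots,0,u)\in\im T$. By rank-nullity,
\[
\dim X=\kappa(i,j)-\kappa(i-1,j),\qquad \dim Y=\kappa(i,j-1)-\kappa(i,j).
\]
For $B\in\MB$, apply Lemma \ref{tangent} to the matrix $N$ that has $B$ in its bottom right block and zeros elsewhere. This gives $BX\subseteq Y$. Hence $E\dim Y\geq E'\dim X$, that is,
\[
\kappa(i,j)\leq\frac{E\,\kappa(i,j-1)+E'\,\kappa(i-1,j)}{E+E'}.
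\]
Put $Z=iE-jE'$. By convexity of the square and the induction hypothesis,
\[
\kappa(i,j)^2\leq\frac{E(Z+E')^2+E'(Z-E)^2}{E+E'}+(i+j-1)EE'=Z^2+(i+j)EE'.\qedhere
\]
\end{proof}

\section{Proofs from Section \ref{equations}}\label{estimates}

\begin{proof}[Proof of Lemma \ref{dimension}]
Let $\alpha=1/(1+e^{\sqrt2})$. Both $\alpha$ and $1-\alpha$ exceed $1/6$. For $0\leq i<k$,
\[
\binom{v}{a+i+1}\Big/\binom{v}{a+i}=\frac{v-a-i}{a+i+1}.
\]
The numerator is within $k$ of $(1-\alpha)v$, and the denominator is within $k$ of $\alpha v$. Each relative error is at most $6k/v\leq1/2$. Since $|\ln(1+\varepsilon)|\leq2|\varepsilon|$ for $|\varepsilon|\leq1/2$, the logarithm of the ratio is within $24k/v=1/k$ of $\ln((1-\alpha)/\alpha)=\sqrt2$.

The same argument applies with $b$ in place of $a$ and $1/(1+e^{-1})$ in place of $\alpha$. There each step changes the logarithm by $-1$, up to an error of $1/k$. At most $k$ steps lead from $(0,0)$ to $\omega$, so $|\ln(D(\omega)/D)-\varphi(\omega)|\leq1$.
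\end{proof}

\begin{proof}[Proof of Claim \ref{calculation}]
For integers $(i,j)\neq(0,0)$ with $|i|,|j|\leq t$,
\[
|\sqrt2\,i-j|=\frac{|2i^2-j^2|}{|\sqrt2\,i+j|}\geq\frac1{3t}.
\]
So the numbers $\varphi(\omega)$, for $\omega\in\Omega_t\cup\{(0,0)\}$, are at distance at least $1/(3t)$ from one another. In particular the $j$-th smallest positive value is at least $j/(3t)$, and the same holds for the absolute values of the negative ones.

Split the exponent into two equal halves. In one half use $|\varphi(\omega)|\geq1/(3t)$. In the other, extend the sum to all $\beta\in\N^{\Omega_t}$. The sum in the claim is then at most
\[
e^{-m(t)/(12t)}\prod_{\omega\in\Omega_t}\frac1{1-e^{-|\varphi(\omega)|/4}}
\leq e^{-40t-\lambda}\prod_{j\geq1}\bigl(1-e^{-j/(12t)}\bigr)^{-2}.
\]
For $\varepsilon>0$,
\[
-\sum_{j\geq1}\ln(1-e^{-j\varepsilon})=\sum_{l\geq1}\frac1{l(e^{l\varepsilon}-1)}\leq\frac{\pi^2}{6\varepsilon}.
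\]
Taking $\varepsilon=1/(12t)$ bounds the last product by $e^{4\pi^2t}\leq e^{40t}$.
\end{proof}

\end{document}
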